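\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\V}{\mathbb V}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Diff}{\operatorname{Diff}}
\renewcommand{\phi}{\varphi}

\begin{document}

\title{Smooth rigidity for very non-algebraic attractors and horseshoes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a generic $C^\infty$ diffeomorphism in any dimension, the stable and unstable Jacobians at the periodic points of a hyperbolic attractor determine the smooth conjugacy class on the whole basin of attraction. The same data determine generic codimension one horseshoes, and hence all basic sets in dimension three, up to Whitney smooth conjugacy. In every finite regularity the statement fails on an open set.
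\end{abstract}
\maketitle

\section{Introduction}

Let $f\colon M\to M$ be a $C^\infty$ diffeomorphism of a closed manifold. By a {\it basic set} we mean an infinite, compact, transitive, locally maximal hyperbolic set $\Lambda$. It is an {\it attractor} if its {\it basin}
$$
\mathcal B(\Lambda)=\{z\in M:\ \dist(f^nz,\Lambda)\to0\ \text{as}\ n\to+\infty\}
$$
is a neighborhood of $\Lambda$. Solenoids, Plykin attractors and derived-from-Anosov attractors are the classical examples.

Let $\Lambda'$ be a basic set of another diffeomorphism $g$, and let $h\colon\Lambda\to\Lambda'$ be a homeomorphism with $h\circ f=g\circ h$. Structural stability provides such an $h$ whenever $g$ is close to $f$. It is bi-H\"older and usually no better. If $h$ comes from a smooth conjugacy, then it preserves the {\it Jacobian data}:
\begin{equation}\label{eq:data}
\big|\det Df^n|_{E^*(z)}\big|=\big|\det Dg^n|_{E^*(hz)}\big|,\qquad z=f^nz\in\Lambda,\quad *=s,u.
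\end{equation}
The smooth classification problem asks for a converse.

The converse holds for expanding circle maps by Shub and Sullivan~\cite{SS}, and for Anosov diffeomorphisms of surfaces by de la Llave, Marco and Moriy\'on, see~\cite{dlL}. Pinto and Rand developed the $C^{1+\text{H\"older}}$ theory of basic sets on surfaces~\cite{PRF}, and Florio and Leguil treated Axiom~A flows in dimension three~\cite{FL}. In all these cases the invariant manifolds are curves. In higher dimensions de la Llave~\cite{dlL} showed that even the full periodic data can fail to determine the smooth conjugacy class. Gogolev and Rodriguez Hertz~\cite{GRH} then discovered that, for expanding maps, such failure is exceptional: Jacobians classify an open and dense set of maps. Their proof uses the smoothness of deck transformations. For diffeomorphisms the corresponding holonomies are only H\"older. The later results which we know of concern Anosov systems in low dimension or codimension~\cite{GRH2,GLRH,GL,MP}, or compare a map with a toral automorphism~\cite{KS,W}.

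Here we prove the following, with no assumption on dimension, bunching or domination. {\it For a generic $C^\infty$ diffeomorphism, every conjugacy of a hyperbolic attractor which preserves the Jacobian data extends to a $C^\infty$ conjugacy between the basins.} Thus the periodic orbits, which lie in a fractal set, determine the dynamics on an open set consisting mostly of wandering points.

Our starting point is an asymptotic expansion along a homoclinic orbit. This idea comes from work on billiards and low dimensional flows~\cite{BDKL,GRH3,GLRH,GL}. We carry the expansion to all orders and use it to match the $\infty$-jets of $f$ and $g$ along all homoclinic orbits. The main difficulty is to pass from these countably many jets to a smooth map. The stable slices of $\Lambda$ may be very thin Cantor sets, so Journ\'e's lemma~\cite{J} does not apply; see~\cite{NT} for Whitney regularity of coboundaries on Cantor sets. We prove instead two contraction inequalities along unstable leaves, which bound the jets uniformly. We then verify Whitney's conditions by a detour through the stable manifold of one periodic point.

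Section~2 states the results and their limitations. Section~3 collects preliminaries on asymptotic expansions. The main theorem is proved in Sections~4 and~5, and its corollaries in Section~6. Section~7 shows that $C^\infty$ cannot be replaced by any finite regularity.

\section{The results}

Smooth always means $C^\infty$. A function is {\it flat} at a point if its Taylor series there vanishes. Numbers $\rho_1,\dots,\rho_d\in\C^*$ are {\it independent} if $\prod\rho_i^{k_i}\ne1$ for all non-zero $k\in\Z^d$.

Let $p$ be a hyperbolic periodic point of period $m$ and put $F=f^m$. Assume that the eigenvalues of $D_pF$ are independent. They are then simple and non-resonant. By Sternberg's theorem~\cite{St} there is a smooth chart at $p$ in which
$$
F(x,y)=(Ax,By),
$$
where $A$ and $B$ are linear, $A$ expands and $B$ contracts. Let $x_i$ and $y_j$ be complex valued linear coordinates which diagonalize $A$ and $B$, with eigenvalues $\lambda_i$ and $\nu_j$. Conjugate eigenvalues are given conjugate coordinates.

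Let $q\ne p$ be a point where $W^u(p)$ and $W^s(p)$ meet transversely. For large $k$ the points $a_*=F^{-k}q$ and $b_*=F^kq$ lie on the $x$-axis and on the $y$-axis, respectively. Write $\tau=F^{2k}$ in the chart, as a map from a neighborhood of $a_*$ to a neighborhood of $b_*$, and let
$$
\zeta=d_{a_*}\log|\det D\tau|.
$$
The $y_j$ are coordinates on $T_{a_*}W^s(p)$ and the $x_i$ are coordinates on $T_{b_*}W^u(p)$. Hence we can write
$$
\zeta|_{T_{a_*}W^s(p)}=\sum_jT^s_j\,dy_j,\qquad
\zeta\circ D\tau^{-1}|_{T_{b_*}W^u(p)}=\sum_iT^u_i\,dx_i .
$$
Borrowing a term from~\cite{GRH}, we call the homoclinic orbit of $q$ {\it very non-algebraic} if the eigenvalues at $p$ are independent and, in some linearizing chart,
\begin{equation}\label{eq:vna}
T^u_i\,x_i(a_*)\ne0\quad\text{and}\quad T^s_j\,y_j(b_*)\neq0\qquad\text{for all } i,j.
\end{equation}
Increasing $k$ multiplies these numbers by powers of the eigenvalues, so the condition does not depend on $k$. It is also invariant under time reversal.

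\begin{theorem}\label{thm:main}
Let $f\colon M\to M$ and $g\colon M'\to M'$ be smooth diffeomorphisms of closed manifolds of the same dimension. Let $h\colon\Lambda\to\Lambda'$ be a conjugacy between basic sets which satisfies~\eqref{eq:data}. Assume that $\Lambda$ contains a very non-algebraic homoclinic orbit, and that either $\Lambda$ is an attractor or $\dim E^u=1$.

Then $h$ extends to a smooth diffeomorphism $\tilde H$ from a neighborhood of $\Lambda$ onto a neighborhood of $\Lambda'$. The maps $\tilde H\circ f$ and $g\circ\tilde H$ have the same $\infty$-jet at every point of $\Lambda$.
\end{theorem}

\begin{remark}
No genericity is required of $g$, and $g$ need not be close to $f$. By time reversal the theorem also applies to repellers and to basic sets with $\dim E^s=1$. Hence it covers all basic sets when $\dim M\le3$. The case $\Lambda=M$ is allowed, and de la Llave's examples show that some hypothesis such as~\eqref{eq:vna} is needed.
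\end{remark}

\begin{corollary}\label{cor:basin}
In the setting of Theorem~\ref{thm:main}, assume that $\Lambda$ is an attractor. Then $\Lambda'$ is an attractor, and $h$ extends uniquely to a smooth diffeomorphism $H\colon\mathcal B(\Lambda)\to\mathcal B(\Lambda')$ such that $H\circ f=g\circ H$.
\end{corollary}

\begin{corollary}\label{cor:generic}
For every closed manifold $M$ there is a residual set $\mathcal R\subset\Diff^\infty(M)$ such that all transverse homoclinic orbits of every $f\in\mathcal R$ are very non-algebraic. Consequently, let $f\in\mathcal R$, and let $h$ be a conjugacy satisfying~\eqref{eq:data} from a basic set $\Lambda$ of $f$ to a basic set of a smooth diffeomorphism of a closed manifold of the same dimension.
\begin{enumerate}
\item If $\Lambda$ is an attractor, then $h$ extends to a smooth conjugacy between the basins.
\item If $\dim M\le3$, then $h$ extends to a smooth diffeomorphism between neighborhoods of the basic sets.
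\end{enumerate}
\end{corollary}

\begin{remark}
Our results fall short of a complete classification in two respects. First, the set $\mathcal R$ is residual, and we do not obtain an open set as in~\cite{GRH}. Second, we do not know whether Theorem~\ref{thm:main} holds for horseshoes with $\dim E^u\geq2$ and $\dim E^s\geq2$. Section~4 does apply to them; the extra assumption is used only in Lemmas~\ref{lem:holder} and~\ref{lem:anchor}.
\end{remark}

The theorem of~\cite{GRH} has a version in each regularity $C^m$, $m\ge2$. For attractors the situation is different.

\begin{proposition}\label{prop:finite}
For every integer $m\ge2$ there is a non-empty $C^1$-open set $\mathcal U\subset\Diff^\infty(S^3)$ with the following property. Every $f\in\mathcal U$ has a solenoid attractor and is a $C^m$ limit of $C^m$ diffeomorphisms $g$ which have the same Jacobian data on the solenoid, but are not $C^1$ conjugate to $f$ on its basin.
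\end{proposition}

\section{Asymptotic expansions at a fixed point}

\subsection{Standard facts}
We use the following facts about a basic set $\Lambda$; see~\cite{Bo,KH}. Local stable and unstable manifolds are uniformly smooth and depend H\"older continuously on the base point. For nearby $z,z'\in\Lambda$ the point $[z,z']=W^s_\loc(z)\cap W^u_\loc(z')$ belongs to $\Lambda$ and is a H\"older function of $(z,z')$. Conjugacies between basic sets are bi-H\"older and respect this bracket. By the Livshits theorem, a H\"older function on $\Lambda$ whose sums over all periodic orbits vanish is the coboundary of a H\"older function. The set $\Lambda$ is an attractor if and only if it contains its local unstable manifolds. In that case compact subsets of the basin approach $\Lambda$ exponentially fast.

Finally, $\Lambda$ is a finite disjoint union of cyclically permuted pieces, on each of which an iterate of $f$ is mixing. If $\Lambda$ is mixing and $p\in\Lambda$ is fixed, then $\Lambda\cap W^u(p)\cap W^s(p)$ is dense in $\Lambda$.

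\subsection{Exponential polynomials}
An {\it exponential polynomial} is a finite sum $\sum_\omega P_\omega(n)\omega^n$, where the $P_\omega$ are polynomials. The numbers $\omega$ with $P_\omega\neq0$ are its {\it bases}. A sequence {\it has an expansion with bases in} $S\subset\C^*$ if, for every $\theta>0$, it differs by $O(\theta^n)$ from an exponential polynomial with bases in $S$. The $P_\omega$ are then uniquely determined. Indeed, an exponential polynomial which is $O(\theta^n)$ has no base of modulus greater than $\theta$, as one sees from the poles of its generating function. A sequence is {\it negligible} if it is $O(\theta^n)$ for every $\theta>0$.

Let $\rho=(\rho_1,\dots,\rho_d)$ be independent numbers of modulus less than $1$, forming a set which is closed under conjugation. The vectors $\rho^n=(\rho_1^n,\dots,\rho_d^n)$ lie in the real vector space
$$
\V=\{\varepsilon\in\C^d:\ \varepsilon_i=\bar\varepsilon_j\ \text{whenever}\ \rho_i=\bar\rho_j\}.
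$$

\begin{lemma}\label{lem:identity}
\begin{enumerate}
\item Let $\Psi$ be smooth near $0\in\V$, with Taylor series $\sum c_\alpha\varepsilon^\alpha$. Then $\Psi(\rho^n)$ has the expansion $\sum c_\alpha(\rho^\alpha)^n$. If $\Psi(\rho^n)$ is negligible, then $\Psi$ is flat at $0$.
\item Let $\Psi$ be smooth near $0\in\V\times\V$. If $\Psi(\rho^n,\rho^{n+j})$ is negligible for every $j\geq0$, then $\Psi$ is flat at $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first statement follows from Taylor's formula, because the numbers $\rho^\alpha$ are distinct. For the second, let $c_{\alpha\beta}$ be the Taylor coefficients of $\Psi$. By the first statement, $\sum_{\alpha+\beta=\gamma}c_{\alpha\beta}(\rho^\beta)^j=0$ for all $\gamma$ and $j$. Hence all $c_{\alpha\beta}$ vanish.
\end{proof}

\subsection{The temporal function}
Let $\phi\colon M\to\R$ be smooth and $z\in\Lambda$. The functions
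$$
\Phi^s_z(z')=\sum_{k\ge0}\big(\phi(f^kz')-\phi(f^kz)\big),\qquad
\Phi^u_z(z')=\sum_{k\ge1}\big(\phi(f^{-k}z')-\phi(f^{-k}z)\big)
$$
are uniformly smooth on $W^s_\loc(z)$ and $W^u_\loc(z)$, respectively, and they depend H\"older continuously on $z$. Let $p\in\Lambda$ be a fixed point. Take $a\in\Lambda\cap W^u_\loc(p)$ and $b\in\Lambda\cap W^s_\loc(p)$ close to $p$, and put $z=[a,b]$. The {\it temporal function} is
\begin{equation}\label{eq:delta}
\begin{aligned}
\Delta(a,b)&=\sum_{k\in\Z}\big(\phi(f^kz)-\phi(f^ka)-\phi(f^kb)+\phi(p)\big)\\
&=\Phi^s_a(z)-\Phi^s_p(b)+\Phi^u_b(z)-\Phi^u_p(a).
\end{aligned}
\end{equation}
The first expression makes sense for H\"older functions on $\Lambda$, and it vanishes for coboundaries.

The next proposition allows resonances and Jordan blocks. We will apply it to $g$, whose eigenvalues are not known in advance.

\begin{proposition}\label{prop:expansion}
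Let $S$ be the multiplicative monoid generated by the stable eigenvalues of $D_pf$ and the inverses of the unstable ones. Then $\Delta(a,f^nb)$ has an expansion with bases in $S$.
\end{proposition}

\begin{proof}
Use a chart in which the local invariant manifolds of $p$ are the axes, and write $f=(f^u,f^s)$. Let $D$ be a small closed ball in the $x$-axis, with $a$ in its interior, on which $\psi=f^{-1}|_D$ is a contraction. Over $D$ the manifold $W^u_\loc(f^nb)$ is the graph of a function $w_n$. Put
$$
\chi_n(x)=\Phi^u_{f^nb}(x,w_n(x))+\sum_{k=0}^{n-1}\big(\phi(f^kb)-\phi(p)\big).
$$
Denote by $\psi_w$ the inverse of $x\mapsto f^u(x,w(x))$. Then
\begin{equation}\label{eq:graph}
\begin{aligned}
w_{n+1}&=f^s(\psi_{w_n},w_n\circ\psi_{w_n}),\\
\chi_{n+1}&=\chi_n\circ\psi_{w_n}+\phi(\psi_{w_n},w_n\circ\psi_{w_n})-\phi(p).
\end{aligned}
\end{equation}
Let $\chi_\infty=\Phi_p^u+\Phi^s_p(b)$ and $v_n=(w_n,\chi_n-\chi_\infty)$. The sequence $v_n$ tends to zero exponentially fast in $C^0(D)$ and is bounded in every $C^k(D)$. By interpolation there is $\theta_0<1$ such that $v_n=O(\theta_0^n)$. Here and in the rest of the proof, estimates hold in every $C^k(D)$, with constants depending on $k$.

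Write~\eqref{eq:graph} as $v_{n+1}=\mathcal Lv_n+Q(v_n)$, where $\mathcal L$ is linear and $Q$ vanishes to second order. Then $\mathcal Lv=\mathcal M\cdot(v\circ\psi)$ for a smooth matrix function $\mathcal M$. The eigenvalues of $\mathcal M(0)$ are $1$ and the stable eigenvalues of $D_pf$. We first treat a linear recurrence.

\smallskip
{\it Claim. Suppose that $v_{n+1}=\mathcal Lv_n+q_n$, where $q_n$ is an exponential polynomial with bases in $S$ up to $O(\theta^n)$. Then so is $v_n$, up to $O(\theta'^n)$, for every $\theta'>\theta$.}
\smallskip

Let $\mathcal F_K$ be the $\mathcal L$-invariant space of functions whose derivatives of order less than $K$ vanish at $0$. There is $\kappa<1$ such that all derivatives of $\psi^n$ are $O(\kappa^n)$. The chain rule gives
$$
\|v\circ\psi^n\|_{C^k}\le C_k\kappa^{Kn}\|v\|_{C^k},\qquad v\in\mathcal F_K,\quad k\ge K.
$$
The products of the matrices $\mathcal M\circ\psi^j$, $0\le j<n$, grow in $C^k$ at an exponential rate which does not depend on $k$. So for large $K$ the spectral radius of $\mathcal L$ on $\mathcal F_K$ is less than $\theta$, in each $C^k$ norm with $k\ge K$.

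On the finite dimensional quotient by $\mathcal F_K$ the eigenvalues of $\mathcal L$ lie in $S$. Hence the Taylor polynomials $\pi_n$ of $v_n$ of degree less than $K$ have the asserted form. The remainders $v_n-\pi_n$ satisfy a recurrence of the same kind in $\mathcal F_K$. There $\omega-\mathcal L$ is invertible for $|\omega|>\theta$, so each forcing term $n^j\omega^n$ with $|\omega|>\theta$ has a particular solution which is a polynomial times $\omega^n$. After subtracting these, what is left is $O(\theta'^n)$. This proves the claim.

Now suppose that $v_n=e_n+O(\theta^n)$, where $\theta\le\theta_0$ and $e_n$ is a real exponential polynomial with bases in $S$. Initially this holds with $e_n=0$ and $\theta=\theta_0$. Since $e_n=O(\theta_0^n)$, we have $Q(v_n)=Q(e_n)+O((\theta\theta_0)^n)$. Moreover $Q(e_n)$ is a smooth function of finitely many decaying quantities $n^j\omega^n$, so it has an expansion with bases in $S$. By the claim we may replace $\theta$ by $\theta\sqrt{\theta_0}$. Iterating, we see that $v_n$ has an expansion with bases in $S$.

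Finally, write $[a,f^nb]=(x_n,w_n(x_n))$. By~\eqref{eq:delta},
$$
\Delta(a,f^nb)=\Phi^s_a(x_n,w_n(x_n))+\chi_n(x_n)-\chi_\infty(a).
$$
By the implicit function theorem, the right hand side is a Lipschitz function of $v_n\in C^1(D)$ which is smooth on finite dimensional families of smooth functions. Substituting the expansion of $v_n$ finishes the proof.
\end{proof}

\section{Proof of the Main Theorem: matching at homoclinic points}

Let $(p,q)$ be the very non-algebraic homoclinic orbit in $\Lambda$. We replace $f$ and $g$ by iterates, and $\Lambda$ by its piece containing $p$. Thus, until Subsection~\ref{sec:end}, $p$ is fixed and $\Lambda$ is mixing. In this section $\Lambda$ is otherwise an arbitrary basic set. Put $p'=h(p)$ and $\rho=(\lambda_i^{-1},\nu_j)$. We write elements of $\V$ as $\varepsilon=(s,t)$, and we denote coordinatewise products by $sx$ and $ty$. For $\varepsilon=\rho^n$ we have $sx=A^{-n}x$ and $ty=B^ny$.

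\subsection{The conjugacy on the axes}
Choose a volume form on $M$ which is the Lebesgue volume of the linearizing chart near $p$. Let $\phi$ be the logarithm of the Jacobian of $f$; it is constant near $p$. Choose any volume form on $M'$ and let $\phi'$ be the logarithm of the Jacobian of $g$. By~\eqref{eq:data} and the Livshits theorem, $\phi-\phi'\circ h$ is a coboundary. Therefore the temporal functions match:
\begin{equation}\label{eq:match}
\Delta(a,b)=\Delta'(ha,hb).
\end{equation}

Take $a\in\Lambda\cap W^u_\loc(p)$ and $b\in\Lambda\cap W^s_\loc(p)$ close to $p$. In the chart, $W^s_\loc(a)$ is a graph $x=X_a(y)$ and $W^u_\loc(b)$ is a graph $y=Y_b(x)$. The equations
$$
\mathbf x=X_a(t\mathbf y),\qquad \mathbf y=Y_b(s\mathbf x)
$$
define smooth functions $\mathbf x(s,t)$ and $\mathbf y(s,t)$ near $0\in\V$, with $\mathbf x(s,0)=a$ and $\mathbf y(0,t)=b$. For $(s,t)=\rho^n$, the point $z_n=[a,f^nb]$ satisfies
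\begin{equation}\label{eq:zn}
z_n=(\mathbf x,t\mathbf y),\qquad f^{-n}z_n=(s\mathbf x,\mathbf y).
\end{equation}
Regard $\Phi^s_a$ as a function of $y$ and $\Phi^u_b$ as a function of $x$. Both vanish at $0$. Denote their first partial derivatives there by $T^s_j(a)$ and $T^u_i(b)$. Since $\phi$ is constant near $p$, formula~\eqref{eq:delta} gives $\Delta(a,f^nb)=\Phi^s_a(t\mathbf y)+\Phi^u_b(s\mathbf x)$. By Lemma~\ref{lem:identity},
\begin{equation}\label{eq:linear}
\Delta(a,f^nb)=\sum_iT^u_i(b)\,x_i(a)\,\lambda_i^{-n}+\sum_jT^s_j(a)\,y_j(b)\,\nu_j^n+\cdots,
\end{equation}
where the omitted terms have other bases.

Near $a_*$ on its stable manifold, $\Phi^s_{a_*}$ equals $\log|\det D\tau|$ up to a constant. Similarly $\Phi^u_{b_*}$ equals $\log|\det D\tau|\circ\tau^{-1}$ up to a constant. Hence for $(a,b)=(a_*,b_*)$ the coefficients displayed in~\eqref{eq:linear} are the non-zero numbers~\eqref{eq:vna}.

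\begin{proposition}\label{prop:axes}
There is a chart at $p'$ in which $g(x,y)=(Ax,By)$, and in which $h$ is the identity on $\Lambda\cap W^u_\loc(p)$ and on $\Lambda\cap W^s_\loc(p)$.
\end{proposition}

\begin{proof}
Let $\rho'_1,\dots,\rho_d'$ be the stable eigenvalues of $D_{p'}g$ and the inverses of the unstable ones, listed with multiplicity. Every $\rho_i$ occurs as a base in the expansion of $\Delta(a_*,f^nb_*)$. By~\eqref{eq:match} and Proposition~\ref{prop:expansion} applied to $g$,
$$
\rho_i=\prod_j(\rho_j')^{K_{ij}}
$$
for a $d\times d$ matrix $K$ of non-negative integers. The $\rho_i$ are independent, so $K$ is non-singular. In particular its column sums $c_j$ are at least $1$. Using~\eqref{eq:data} at $p$ we get
$$
\prod_j|\rho'_j|=\prod_i|\rho_i|=\prod_j|\rho_j'|^{c_j}.
$$
Hence all $c_j$ equal $1$, and $K$ is a permutation matrix.

We check that this permutation respects the stable and unstable types. The product of the $\rho_i$ of unstable type is real, and its modulus is the inverse of the unstable Jacobian. The same is true for $g$. So the squares of the two products agree. By independence, the two products run over the same subset of $\{\rho_i\}$.

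Thus $D_{p'}g$ and $D_pf$ have the same simple, non-resonant spectrum, and Sternberg's theorem gives a chart in which $g=(A,B)$. Changing the volume form on $M'$ does not affect $\Delta'$. So formula~\eqref{eq:linear} holds for $g$ as well. Comparing the coefficients of $\lambda_i^{-n}$ for $b=b_*$ gives
$$
T^u_i(b_*)\,x_i(a)=T'^u_i(hb_*)\,x_i(ha)\qquad\text{for all }a .
$$
The left hand side is non-zero at $a=a_*$. Hence $x_i(ha)$ is a fixed non-zero multiple of $x_i(a)$. In the same way $y_j(hb)$ is a fixed non-zero multiple of $y_j(b)$. Conjugate coordinates have conjugate multiples. Rescaling the chart at $p'$ accordingly proves the proposition.
\end{proof}

Let $H_0$ be the local conjugacy near $p$ which is the identity in these charts. For $z\in W^u(p)$ and for $z\in W^s(p)$, respectively, define germs at $z$ by
$$
H^u_z=g^n\circ H_0\circ f^{-n},\qquad H^s_z=g^{-n}\circ H_0\circ f^n,\qquad n\ \text{large}.
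$$
They do not depend on $n$. Along a compact piece of $W^u(p)$ or of $W^s(p)$ they are the germs of a single smooth map. At points $z\in\Lambda$ they take the value $h(z)$.

\subsection{Jets at homoclinic points}
The points $a_*$ and $b_*$ are homoclinic. So on $\Lambda\cap W^u_\loc(b_*)$ and on $\Lambda\cap W^s_\loc(a_*)$ the map $h$ is the restriction of a smooth map, given by $H^u$ and by $H^s$, respectively. Near $b_*$ and $a_*$ we write these smooth maps as
$$
(x,Y_{b_*}(x))\mapsto(u(x),v(x)),\qquad (X_{a_*}(y),y)\mapsto(U(y),V(y)).
$$

\begin{lemma}\label{lem:flat}
The maps $(u,v)-(\mathrm{id},Y_{b_*})$ and $(U,V)-(X_{a_*},\mathrm{id})$ are flat at $0$.
\end{lemma}

\begin{proof}
Use~\eqref{eq:zn} with $(a,b)=(a_*,b_*)$. The relation $h(z_n)=g^nh(f^{-n}z_n)$ reads
\begin{equation}\label{eq:formal}
u(s\mathbf x)=s\,U(t\mathbf y),\qquad t\,v(s\mathbf x)=V(t\mathbf y)
\end{equation}
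for $(s,t)=\rho^n$. By Lemma~\ref{lem:identity}, these are identities of formal power series in $(s,t)$. By~\eqref{eq:vna}, the maps $s\mapsto sa_*$ and $t\mapsto tb_*$ are linear isomorphisms onto the two axes.

Put $t=0$ in the first identity. Since $U(0)=a_*$, we get $u(sa_*)=sa_*$, so $u=\mathrm{id}$ formally. Putting $s=0$ in the second identity gives $V=\mathrm{id}$ formally. Now~\eqref{eq:formal} reduces to $U(t\mathbf y)=\mathbf x$ and $v(s\mathbf x)=\mathbf y$. At $s=0$ the former gives $U(tb_*)=X_{a_*}(tb_*)$. At $t=0$ the latter gives $v(sa_*)=Y_{b_*}(sa_*)$.
\end{proof}

Now consider an arbitrary homoclinic orbit of $p$ in $\Lambda$. Let $a$ and $b=f^l(a)$ be points of this orbit on the $x$-axis and on the $y$-axis, close to $p$, and put $\tau_f=f^l$. For $(s,t)=\rho^n$ and $(s',t')=\rho^k$, the local unstable manifold of $f^nb_*$ and the local stable manifold of $f^{-k}a_*$ are the graphs
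$$
G_n=\{y=t\,Y_{b_*}(sx)\},\qquad G'_k=\{x=s'X_{a_*}(t'y)\}.
$$
For large $n$ and $k$ let $Z_{n,k}$ be the point of $G_n\cap\tau_f^{-1}G'_k$ near $a$. It is the bracket of the points $\tau_f^{-1}[f^{-k}a_*,b]$ and $[a,f^nb_*]$, so it belongs to $\Lambda$.

\begin{lemma}\label{lem:determine}
Let $\Psi$ be smooth near $a$. If $\Psi(Z_{n,n+j})$ is negligible for every $j\ge0$, then $\Psi$ is flat at $a$. In particular, a smooth function which vanishes on $\Lambda$ is flat at every point of $\Lambda$.
\end{lemma}

\begin{proof}
By transversality, $(y,x\circ\tau_f)$ is a coordinate system near $a$. The implicit function theorem gives a smooth map $Z$, defined near $0\in\V\times\V$, with $Z_{n,k}=Z(\rho^n,\rho^k)$. On the subspace $\{s=0,\ t'=0\}$ this map is given by $y=tb_*$ and $x\circ\tau_f=s'a_*$. Hence $Z$ is a submersion at $0$. By Lemma~\ref{lem:identity}, $\Psi\circ Z$ is flat at $0$, and so $\Psi$ is flat at $a$. The last statement follows because homoclinic points are dense in $\Lambda$.
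\end{proof}

\begin{proposition}\label{prop:jets}
At every point of $\Lambda\cap W^u(p)\cap W^s(p)$, the germs $H^u$ and $H^s$ have the same $\infty$-jet.
\end{proposition}

\begin{proof}
Fix $j\geq 0$ and let $Z=Z_{n,n+j}$. The point $f^{-n}Z$ lies in $\Lambda\cap W^u_\loc(b_*)$ and is exponentially close to $b_*$. By Lemma~\ref{lem:flat}, $h(f^{-n}Z)-f^{-n}Z$ is negligible. Applying the linear map $(A,B)^n$, we see that $h(Z)-Z$ is negligible. In the same way, using the point $f^{n+j}\tau_fZ\in W^s_\loc(a_*)$, we see that $h(\tau_fZ)-\tau_fZ$ is negligible.

Put $\tau_g=g^l$. Since $h\circ\tau_f=\tau_g\circ h$, the sequence $\tau_g(Z)-\tau_f(Z)$ is negligible. By Lemma~\ref{lem:determine}, $\tau_g$ and $\tau_f$ have the same $\infty$-jet at $a$. In the charts we have $H^u_b=\tau_g\circ\tau_f^{-1}$ and $H^s_b=\mathrm{id}$. So the two jets agree at $b$, and by equivariance they agree along the whole orbit.
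\end{proof}

\section{Proof of the Main Theorem: Whitney regularity}

Put $\Lambda^u=\Lambda\cap W^u(p)$, which is dense in $\Lambda$. We will show that the jets of $H^u$ on $\Lambda^u$ extend to a Whitney field on $\Lambda$.

Embed $M'$ in a Euclidean space and extend $g$ to a smooth self-map $\hat g$ of this space with bounded derivatives. We regard the germs $H^u_z$ as vector valued. Choose a metric on $M$ such that $\|Df^{-1}\|\le\kappa<1$ along local unstable manifolds. Let $B_r(z)$ be the ball of small radius $r$ in $W^u(z)$, so that $f^{-1}B_r(fz)\subset B_r(z)$. For a tensor field $\sigma$ along $B_r(z)$, let $|\sigma|_{k,z}$ be the maximum over $B_r(z)$ of the norms of its leafwise covariant derivatives of order at most $k$. Define smooth tensor fields along $W^u(p)$ by
$$
\sigma_j(z)=(\nabla^jH^u_z)(z),\qquad j\ge0,
$$
where $\nabla$ is the Levi-Civita connection of $M$. Thus $\sigma_j$ records the derivatives in all directions, and $\sigma_0=h$ on $\Lambda^u$.

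Let $W^s_R=f^{-R}(W^s_\loc(p))$. Two facts about these discs will be used.
\begin{enumerate}
\item[(a)] There is a constant $C_0$ such that, for $z\in\Lambda$ and small $\ell>0$, the ball $B_\ell(z)$ meets $\Lambda\cap W^s_R$ whenever $R\ge C_0|\log\ell|$.
\item[(b)] There is a constant $L$ such that, for every $N$, the derivatives of $H^s$ of order $N$ are bounded by $C_NL^{NR}$ on $W^s_R$.
\end{enumerate}
For a fixed small radius, some $R$ works in (a) by density of $\Lambda\cap W^s(p)$ and local product structure. The general case follows by pulling back. Fact (b) is the chain rule for $g^{-R}\circ H_0\circ f^R$. By Proposition~\ref{prop:jets}, fact (b) also bounds the $\sigma_j$ at the points of $\Lambda^u\cap W^s_R$.

\subsection{Derivatives along the unstable manifold}

\begin{lemma}\label{lem:holder}
There are $r>0$ and $\beta\in(0,1)$ such that $\sigma_0$ is $\beta$-H\"older on $B_r(z)$, uniformly in $z\in\Lambda^u$.
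\end{lemma}

\begin{proof}
If $\Lambda$ is an attractor, then $B_r(z)\subset\Lambda$ and $\sigma_0=h$ there.

Assume that $\dim E^u=1$. Then $\sigma_0$ is a diffeomorphism between the curves $W^u(p)$ and $W^u(p')$. Let $J$ be the absolute value of its derivative with respect to arc length. We have
\begin{equation}\label{eq:J}
J(fz)=J(z)\,\frac{|g'(\sigma_0(z))|}{|f'(z)|},
\end{equation}
where $f'$ and $g'$ denote derivatives along these curves. By~\eqref{eq:data} and the Livshits theorem, a positive continuous function $J_0$ on $\Lambda$ satisfies the same equation. The ratio $J/J_0$ is invariant on $\Lambda^u$. Following backward orbits to $p$, we see that it is constant. Hence $J$ is bounded on $\Lambda^u$.

Let $z'\in B_r(z)$, and suppose that $\sigma_0$ maps the arc $[z,z']$ into $W^u_\loc(hz)$. Both arcs shrink exponentially under backward iteration, so~\eqref{eq:J} gives $J\le CJ(z)$ on $[z,z']$. The image of the arc therefore has length $O(r)$. If $r$ is small, then by continuity in $z'$ the supposition holds on all of $B_r(z)$. Thus $\sigma_0$ is uniformly Lipschitz.
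\end{proof}

\begin{lemma}\label{lem:tame}
For every $k$ we have $\sup_{z\in\Lambda^u}|\sigma_0|_{k,z}<\infty$.
\end{lemma}

\begin{proof}
We may assume that $k\geq 2$ and $\|D\hat g\|\kappa^k\le\frac12$. Put $N(z)=|\sigma_0|_{k,z}$. Lemma~\ref{lem:holder} and interpolation between $C^\beta$ and $C^k$ on $B_r(z)$ give
$$
|\sigma_0|_{j,z}\le C(1+N(z))^{\frac{j-\beta}{k-\beta}},\qquad 1\le j\le k.
$$
Differentiate the identity $\sigma_0=\hat g\circ\sigma_0\circ f^{-1}$ at most $k$ times along the leaf. Exactly one term contains a derivative of $\sigma_0$ of order $k$, and it is bounded by $\frac12N(z)$. Every other term has a bounded coefficient. It contains either one derivative of order less than $k$, or at least two derivatives whose orders add up to at most $k$. Adding the exponents, we obtain
$$
N(fz)\le\tfrac12N(z)+C(1+N(z))^{\frac{k-2\beta}{k-\beta}}.
$$
The last exponent is less than $1$. So there is $K$ such that $N(fz)\le\max\{N(z),K\}$. Every point of $\Lambda^u$ is a forward iterate of a point of $\Lambda\cap W^u_\loc(p)$, where $N$ is bounded.
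\end{proof}

\subsection{Transverse derivatives}
We have no a priori bound on $\sigma_j$ for $j\ge1$. However, these fields satisfy linear equations, and they are bounded on each $\Lambda^u\cap W^s_R$. The next lemma makes this sufficient.

\begin{lemma}\label{lem:anchor}
Given $k\ge1$ and $\epsilon>0$, for every sufficiently small $r$ there are $R$ and $C$ such that
$$
|\sigma|_{k-1,z}\le\epsilon|\sigma|_{k,z}+C\max\{|\sigma(a)|:\ a\in B_r(z)\cap\Lambda\cap W^s_R\}
$$
for all $z\in\Lambda$ and all smooth tensor fields $\sigma$ of a given type along $B_r(z)$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be an attractor. Interpolation gives $|\sigma|_{k-1,z}\le\frac\epsilon2|\sigma|_{k,z}+C|\sigma|_{0,z}$. By (a), for any $\eta>0$ and for $R$ large, the set over which the maximum is taken is $\eta$-dense in $B_r(z)$. So $|\sigma|_{0,z}$ exceeds this maximum by at most a constant times $\eta|\sigma|_{1,z}$. It remains to take $\eta$ small.

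Now let $\dim E^u=1$. No point of $\Lambda$ is isolated in the intersection of $\Lambda$ with its unstable leaf. By (a) and compactness, for $R$ large every $B_r(z)$ contains $k$ points of $\Lambda\cap W^s_R$ which are separated uniformly in $z$. Write $\sigma$ in a parallel frame as a function of arc length, and subtract its Lagrange interpolation polynomial at these points. By Rolle's theorem, the derivatives of the difference of order less than $k$ are $O(r|\sigma|_{k,z})$. The polynomial is controlled by the maximum. It remains to take $r$ small.
\end{proof}

\begin{proposition}\label{prop:bounded}
For all $j$ and $k$ there is $r>0$ such that $\sup_{z\in\Lambda^u}|\sigma_j|_{k,z}<\infty$.
\end{proposition}

\begin{proof}
We use induction on $j$. The case $j=0$ is Lemma~\ref{lem:tame}. For $j\geq1$, the relation $H^u_{fz}=\hat g\circ H^u_z\circ f^{-1}$ gives
$$
\sigma_j(fz)=D\hat g(\sigma_0(z))\circ\sigma_j(z)\circ(D_{fz}f^{-1})^{\otimes j}+\mathcal E_j(z).
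$$
Here $\mathcal E_j$ is a polynomial in $\sigma_1,\dots,\sigma_{j-1}$ whose coefficients are smooth functions of $z$ and $\sigma_0(z)$. We may assume that $k$ is so large that $\|D\hat g\|\,\|Df^{-1}\|^j\kappa^k\le\frac14$. Differentiate $k$ times along the leaf and use the induction hypothesis. For all small $r$ we get
$$
|\sigma_j|_{k,fz}\le\tfrac14|\sigma_j|_{k,z}+C_1|\sigma_j|_{k-1,z}+C_1,
$$
where $C_1$ does not depend on $r$. Apply Lemma~\ref{lem:anchor} with $\epsilon=1/(4C_1)$. The maximum in that lemma is bounded independently of $z\in\Lambda^u$, by Proposition~\ref{prop:jets} and (b). Hence $|\sigma_j|_{k,fz}\le\frac12|\sigma_j|_{k,z}+C_2$, and we conclude as in Lemma~\ref{lem:tame}.
\end{proof}

\subsection{Whitney's conditions}
We work in a finite atlas of $M$. Let $P^N_z$ be the Taylor polynomial of degree $N$ of $H^u_z$ at $z$. We will use the following form of Taylor's formula. Suppose that a map is smooth near a curve $\gamma$ of length $O(\ell)$ which joins $z$ to $z'$, and that its derivatives of order $N+1$ are bounded by $K$ on $\gamma$. Then its Taylor polynomials satisfy
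\begin{equation}\label{eq:taylor}
|\partial^\alpha(P^N_z-P^N_{z'})|\le C_NK\ell^{N+1-|\alpha|},\qquad |\alpha|\le N,
\end{equation}
at all points within distance $O(\ell)$ of $\gamma$. To see this, differentiate $P^N_{\gamma(t)}$ in $t$: all terms cancel except those containing derivatives of order $N+1$.

\begin{lemma}\label{lem:whitney}
There is $c>0$ such that for every $N$, and all sufficiently close $z,z'\in\Lambda^u$,
$$
|\partial^\alpha(P^N_z-P^N_{z'})(z')|\le C_N\dist(z,z')^{c(N+1-|\alpha|)},\qquad|\alpha|\le N.
$$
\end{lemma}

\begin{proof}
Put $\eta=\dist(z,z')$ and $\ell=\eta^c$. By (a), there is a point $a\in B_\ell(z)\cap\Lambda\cap W^s_R$ with $R=\lceil C_0|\log\ell|\rceil$. Let $a'=[a,z']$. We have $a=[a,z]$ and the bracket is H\"older. So $a$ and $a'$ are joined in $W^s_{R+1}$ by a curve of length at most $\ell'=C\eta^{\beta'}$, for some fixed $\beta'\in(0,1]$. Choose $c$, independently of $N$, so small that
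$$
\ell'\le\ell\qquad\text{and}\qquad L^{R+1}\le(\ell')^{-1/2}
$$
for all small $\eta$. Then $z,a,a',z'$ lie within distance $O(\ell)$ of one another.

The pairs $z,a$ and $a',z'$ are joined by curves of length $O(\ell)$ in $W^u(p)$. By Proposition~\ref{prop:bounded} and~\eqref{eq:taylor},
\begin{equation}\label{eq:unstable}
\partial^\alpha(P^N_z-P^N_a)(z')\quad\text{and}\quad\partial^\alpha(P^N_{a'}-P^N_{z'})(z')\quad\text{are}\quad O(\ell^{N+1-|\alpha|}).
\end{equation}

The points $a$ and $a'$ are homoclinic. By Proposition~\ref{prop:jets}, their Taylor polynomials are also those of $H^s$. On the stable curve between them, (b) bounds the derivatives of $H^s$ of order $2N+2$ by $C_N(\ell')^{-(N+1)}$. So~\eqref{eq:taylor}, in degree $2N+1$, gives
$$
\partial^\alpha(P^{2N+1}_a-P^{2N+1}_{a'})(a')=O\big((\ell')^{N+1-|\alpha|}\big),\qquad|\alpha|\le N.
$$
By Proposition~\ref{prop:bounded} the coefficients of $P^{2N+1}_a$ are bounded. Hence the same estimate holds for $\partial^\alpha(P^N_a-P^N_{a'})(a')$. Expanding the polynomial $P^N_a-P^N_{a'}$ about $a'$, we get $\partial^\alpha(P^N_a-P^N_{a'})(z')=O(\ell^{N+1-|\alpha|})$. Together with~\eqref{eq:unstable} this proves the lemma.
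\end{proof}

Given $m$, choose $N$ with $c(N+1-m)\ge m+1$. The coefficients of $P^N_z$ are bounded, so Lemma~\ref{lem:whitney} implies
$$
|\partial^\alpha(P^m_z-P^m_{z'})(z')|\le C_m\dist(z,z')^{m+1-|\alpha|},\qquad|\alpha|\le m.
$$
In particular the jets are uniformly continuous on $\Lambda^u$. They extend to $\Lambda$ and satisfy the same estimates there. By Whitney's extension theorem~\cite{Wh}, $h$ is the restriction of a smooth vector valued map on $M$. Composing with the nearest point projection to $M'$, we obtain a smooth $M'$-valued extension $\tilde H$ of $h$ to a neighborhood of $\Lambda$.

\subsection{End of the proof}\label{sec:end}
After Proposition~\ref{prop:axes}, we used only the following information about $f$ and $h$:
\begin{itemize}
\item the conclusion of that proposition, with independent eigenvalues;
\item the non-vanishing of all coordinates of $a_*$ and $b_*$;
\item condition~\eqref{eq:data};
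\item the assumption that $\Lambda$ is an attractor or $\dim E^u=1$.
\end{itemize}
All of these hold for $g$ and $h^{-1}$ as well. For the last one, note that if $\Lambda$ is an attractor, then Proposition~\ref{prop:axes} gives $W^u(p')\subset\Lambda'$. By density, $\Lambda'$ then contains all its local unstable manifolds, so it is an attractor. Hence $h^{-1}$ also has a smooth extension $\tilde H^-$.

We now return to the original maps and basic sets. Near the other pieces of $\Lambda$ we extend $h$ by the maps $g^i\circ\tilde H\circ f^{-i}$, and we treat $h^{-1}$ similarly. The last statement of Lemma~\ref{lem:determine} carries over to all pieces by applying $f$. The maps $\tilde H\circ f$ and $g\circ\tilde H$ agree on $\Lambda$, so they have the same $\infty$-jets there. The same is true of $\tilde H^-\circ\tilde H$ and the identity. Thus $D\tilde H$ is invertible on $\Lambda$. Since $\tilde H$ is injective on the compact set $\Lambda$, it is a diffeomorphism on a neighborhood of $\Lambda$. This proves Theorem~\ref{thm:main}.\qed

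\section{Proofs of Corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:basin}]
We have already seen that $\Lambda'$ is an attractor. The rest is the classical argument for removing a flat error from a conjugacy, as in~\cite{St}. Let $K\subset\mathcal B(\Lambda)$ be compact. For large $n$ the map $H_n=g^{-n}\circ\tilde H\circ f^n$ is defined near $K$. The derivatives of $f^n$ and $g^{-n}$ of any given order grow at most exponentially. Hence, for each $k$,
$$
\|H_{n+1}-H_n\|_{C^k(K)}\le C_k^n\,\|g^{-1}\circ\tilde H\circ f-\tilde H\|_{C^k(f^nK)}.
$$
The difference on the right is flat on $\Lambda$, and $f^nK$ approaches $\Lambda$ exponentially fast. So the right hand side is negligible. Therefore $H_n$ converges to a smooth map $H$ on $\mathcal B(\Lambda)$, with $H\circ f=g\circ H$ and $H|_\Lambda=h$. By continuity, $H$ takes values in $\mathcal B(\Lambda')$.

Suppose that $H$ and $H'$ are two smooth maps with these properties. By Lemma~\ref{lem:determine} they have the same $\infty$-jets on $\Lambda$. For $z\in\mathcal B(\Lambda)$ we have
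$$
\dist(Hz,H'z)\le\|Dg^{-1}\|^n\dist(Hf^nz,H'f^nz)\to0,
$$
so $H=H'$. Finally, construct $H^-$ from $\tilde H^-$ in the same way. The uniqueness argument shows that $H^-\circ H$ and $H\circ H^-$ are the identity maps.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:generic}]
Every basic set contains a transverse homoclinic orbit. So it is enough to construct $\mathcal R$.

Hyperbolic periodic points and their transverse homoclinic points persist under perturbation. By second countability, it suffices to consider an open set $\mathcal O\subset\Diff^\infty(M)$ on which we have a continuation $(p_f,q_f)$ of one such pair. We must show that the set $\mathcal G$ of those $f\in\mathcal O$ for which this pair is very non-algebraic is residual in $\mathcal O$.

Each multiplicative relation among the eigenvalues at $p_f$ defines a closed nowhere dense set. Hence the eigenvalues are independent for a residual set of $f$. The set $\mathcal G$ is the projection of a Borel set of pairs consisting of a diffeomorphism and a chart. It is therefore analytic and has the Baire property~\cite{Ke}. Suppose that it is not residual. Then it is meager in some non-empty open set $\mathcal O'\subset\mathcal O$. After shrinking $\mathcal O'$, we can find a ball $V\subset M$ such that, for all $f\in\mathcal O'$, we have $q_f\in V$ and $\overline V$ meets neither the orbit of $p_f$ nor the rest of the orbit of $q_f$.

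Let $\mathcal D$ be a countable dense set of diffeomorphisms supported in $V$. For each $\psi\in\mathcal D$, the map $f\mapsto f\circ\psi$ is a homeomorphism of $\Diff^\infty(M)$. So there is $f\in\mathcal O'$, with independent eigenvalues at $p_f$, such that $f\circ\psi\notin\mathcal G\cap\mathcal O'$ for all $\psi\in\mathcal D$.

Fix a small linearizing chart for $f$ at $p_f$. It also linearizes the return map of $f\circ\psi$ for every $\psi$ supported in $V$. In this chart the numbers~\eqref{eq:vna} depend continuously on $\psi$ near the identity. We will reach a contradiction by making them all non-zero with $\psi$ arbitrarily close to the identity.

First let $\psi$ be a small translation near $q_f$, in some local coordinates. The new homoclinic orbit passes through the point $q'$ of the local piece of $W^u(p_f)$ for which $\psi(q')$ lies in the local piece of $W^s(p_f)$. By transversality, the pair $(q',\psi(q'))$ ranges over a neighborhood of $(q_f,q_f)$ in the product of these pieces. Hence we can arrange that all coordinates of $a_*$ and $b_*$ are non-zero.

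Next take coordinates $w$ centered at $q'$. Precompose $\psi$ with a diffeomorphism which equals $w\mapsto w+\xi(w)w$ near $q'$, where $\xi$ is a small linear form. This changes neither the homoclinic orbit nor the first derivatives along it. It changes the differential of the logarithm of the Jacobian at $q'$ by $(d+1)\xi$, where $d=\dim M$. So it adds an arbitrary small covector to $\zeta$. The numbers $T^u_i$ and $T^s_j$ are linear coordinates of $\zeta$, so we can make all of them non-zero.
\end{proof}

\section{Examples in finite regularity}

\begin{proof}[Proof of Proposition~\ref{prop:finite}]
On the solid torus $\R/\Z\times\{y\in\C:|y|\le1\}$ consider the solenoid map
$$
f_0(x,y)=\big(2x,\ \epsilon e^{2\pi ilx}y+\tfrac12e^{2\pi ix}\big).
$$
Embed the solid torus in $S^3$ in the standard way. The image of its core is unknotted. So $f_0$ extends to a diffeomorphism of $S^3$ for a suitable integer $l$, which adjusts the framing. The norm of $Df_0$ on the solid torus is bounded independently of $\epsilon$. Take $\epsilon$ small in terms of $m$, and let $\mathcal U$ be a small $C^1$ neighborhood of $f_0$.

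Let $f\in\mathcal U$. By the $C^r$ section theorem~\cite{HPS}, the stable foliation of $f$ on the solid torus is $C^{m+2}$. Hence, on a slightly smaller solid torus, there are $C^{m+2}$ coordinates in which
$$
f(x,y)=(F(x),G_x(y)),
$$
where $F$ is an expanding circle map of degree two. Put $\phi=\log|\det DG_x|$ and
$$
u(x,y)=\sum_{n\ge0}\big(\phi(f^n(x,y))-\phi(f^n(x,0))\big).
$$
The $C^m$ norm of $\partial_y(\phi\circ f^n)$ is $O((C_m\epsilon)^n)$, where $C_m$ does not depend on $\epsilon$. So $u$ is $C^m$. The function $\phi+u\circ f-u$ depends only on $x$. It is the logarithm of the Jacobian of $G_x$ with respect to the area forms $e^{u(x,y)}\,d\mathrm{Area}(y)$ on the fibers.

Let $p$ be the fixed point of $f$ in the solenoid. Let $\Psi_t$ be the fiberwise Hamiltonian flow, for these area forms, of a function which is smooth in our coordinates, is supported near $p$, and has a critical point at $p$. The diffeomorphisms $g_t=\Psi_t\circ f$ are $C^m$, and they converge to $f$ in $C^m$ as $t\to0$. They are skew products over the same map $F$, with the same fiber Jacobian, which is a function of $x$ alone. The continuation of a periodic point has the same $x$-coordinate, because periodic points of $F$ of a given period are isolated. Hence $g_t$ and $f$ have the same stable and unstable Jacobian data.

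Let $D$ be the derivative of $f$ along the fiber at $p$. For $g_t$ it becomes $e^{tS}D$, where $S$ can be any traceless $2\times2$ matrix. If $S^2=I$, then
$$
\operatorname{tr}(e^{tS}D)=\cosh t\,\operatorname{tr}D+\sinh t\,\operatorname{tr}(SD).
$$
Traceless matrices with $S^2=I$, together with $I$, span all $2\times2$ matrices. So for a suitable $S$ this trace is not constant in $t$. For arbitrarily small $t$, the maps $g_t$ and $f$ then have different eigenvalues at their unique fixed points in the basins. Therefore they are not $C^1$ conjugate on the basins.
\end{proof}

\begin{thebibliography}{BDKL}

\bibitem[BDKL]{BDKL} P. B\'alint, J. De Simoi, V. Kaloshin, M. Leguil, {\it Marked length spectrum, homoclinic orbits and the geometry of open dispersing billiards}, arXiv:1809.08947.

\bibitem[Bo]{Bo} R. Bowen, {\it Equilibrium states and the ergodic theory of Anosov diffeomorphisms}, Lecture Notes in Math. 470, Springer, 1975.

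\bibitem[dlL]{dlL} R. de la Llave, {\it Smooth conjugacy and S-R-B measures for uniformly and non-uniformly hyperbolic systems}, Comm. Math. Phys. 150 (1992), 289--320.

\bibitem[FL]{FL} A. Florio, M. Leguil, {\it Smooth conjugacy classes of 3D Axiom A flows}, arXiv:2010.04120.

\bibitem[GL]{GL} A. Gogolev, M. Leguil, {\it Deformation and perturbative rigidity near de la Llave examples}, arXiv:2601.08593.

\bibitem[GLRH]{GLRH} A. Gogolev, M. Leguil, F. Rodriguez Hertz, {\it Smooth rigidity for 3-dimensional dissipative Anosov flows}, arXiv:2510.23872.

\bibitem[GRH1]{GRH} A. Gogolev, F. Rodriguez Hertz, {\it Smooth rigidity for very non-algebraic expanding maps}, arXiv preprint, 2019.

\bibitem[GRH2]{GRH2} A. Gogolev, F. Rodriguez Hertz, {\it Smooth rigidity for very non-algebraic Anosov diffeomorphisms of codimension one}, arXiv preprint, 2021.

\bibitem[GRH3]{GRH3} A. Gogolev, F. Rodriguez Hertz, {\it Smooth rigidity for 3-dimensional volume preserving Anosov flows and weighted marked length spectrum rigidity}, arXiv:2210.02295.

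\bibitem[HPS]{HPS} M. Hirsch, C. Pugh, M. Shub, {\it Invariant manifolds}, Lecture Notes in Math. 583, Springer, 1977.

\bibitem[J]{J} J.-L. Journ\'e, {\it A regularity lemma for functions of several variables}, Rev. Mat. Iberoamericana 4 (1988), 187--193.

\bibitem[KS]{KS} B. Kalinin, V. Sadovskaya, {\it Periodic data rigidity for cocycles and hyperbolic automorphisms}, arXiv:2604.13401.

\bibitem[KH]{KH} A. Katok, B. Hasselblatt, {\it Introduction to the modern theory of dynamical systems}, Cambridge University Press, 1995.

\bibitem[Ke]{Ke} A. Kechris, {\it Classical descriptive set theory}, Graduate Texts in Math. 156, Springer, 1995.

\bibitem[MP]{MP} J. Marshall Reber, S. Pavez-Molina, {\it Local smooth rigidity of Anosov diffeomorphisms in $\mathbb T^3$}, arXiv:2603.29155.

\bibitem[NT]{NT} M. Nicol, A. T\"or\"ok, {\it Whitney regularity for solutions to the coboundary equation on Cantor sets}, Math. Phys. Electron. J. 13 (2007).

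\bibitem[PRF]{PRF} A. Pinto, D. Rand, F. Ferreira, {\it Fine structures of hyperbolic diffeomorphisms}, Springer, 2009.

\bibitem[SS]{SS} M. Shub, D. Sullivan, {\it Expanding endomorphisms of the circle revisited}, Ergodic Theory Dynam. Systems 5 (1985), 285--289.

\bibitem[St]{St} S. Sternberg, {\it On the structure of local homeomorphisms of Euclidean $n$-space, II}, Amer. J. Math. 80 (1958), 623--631.

\bibitem[W]{W} Z. J. Wang, {\it Global periodic-data rigidity for irreducible toral automorphisms}, arXiv:2606.29603.

\bibitem[Wh]{Wh} H. Whitney, {\it Analytic extensions of differentiable functions defined in closed sets}, Trans. Amer. Math. Soc. 36 (1934), 63--89.

\end{thebibliography}

\end{document}
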